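\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fk{\mathfrak k}\def\fl{\mathfrak l}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\fs{\mathfrak s}
\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cI{\mathcal I}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cW{\mathcal W}\def\cZ{\mathcal Z}
\def\ga{\alpha}\def\gl{\lambda}\def\gf{\varphi}\def\gd{\delta}
\def\Ad{\operatorname{Ad}}\def\ad{\operatorname{ad}}\def\Re{\operatorname{Re}}
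\def\AC{\mathrm{AC}}\def\ev{\mathrm{ev}}\def\pr{\mathrm{pr}}\def\EH{\mathrm H}
\def\inp#1#2{\langle #1,#2\rangle}
\begin{document}
\title{An explicit Paley--Wiener theorem\\ for real reductive Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a real reductive Lie group of the Harish-Chandra class, with maximal compact subgroup $K$. By a theorem of J.~Arthur \cite{A}, obtained earlier by O.A.~Campoli \cite{C} in split rank one, the Fourier transforms of the $K$-finite test functions on $G$ are characterized by a growth estimate and by the Arthur--Campoli relations. E.P.~van den Ban and H.~Schlichtkrull \cite{BS1} derived this theorem from their work on symmetric spaces \cite{BS2,BS3}, and extended it to $K$-finite generalized functions.

These theorems do not say what the relations are. They impose every linear relation between Taylor coefficients that the Eisenstein integrals happen to satisfy. The conditions in P.~Delorme's theorem \cite{D2}, which are equivalent by \cite{BSo}, are also implicit: they refer to all invariant subspaces of all finite sums of derived principal series. Explicit relations have been found in special cases, such as $\mathrm{SL}(2,\R)$ \cite{EM}, complex groups \cite{Z}, groups with one conjugacy class of Cartan subgroups \cite{D1}, and functions on $G/K$ \cite{He}. M.~Olbrich and G.~Palmirotta \cite{OP2} treat $\mathrm{SL}(2,\R)^d$ and real hyperbolic spaces, by a criterion for real rank one whose application requires the composition series of the principal series.

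In this paper we determine the relations for every $G$ and all $K$-types. To each simple restricted root we attach one three-term recursion, (\ref{rec}) below. Its coefficients are one element of $\fk$ and the Casimir element of $\fm$. The main result, Theorem \ref{main}, is that
\begin{quote}
\emph{an entire function of Paley--Wiener growth is a Fourier transform if and only if none of these recursions, started at that function, produces a pole.}
\end{quote}
This holds for smooth and for generalized functions. It involves no $C$-functions, intertwining operators or composition series. If the functional equations for the simple reflections are imposed as well, then an explicit finite number of steps suffices, and our bound for this number is sharp. We also prove that the Arthur--Campoli relations of $G$ are spanned by those of its standard Levi subgroups of semisimple split rank one. For split groups the conditions become divisibility by explicit products of linear factors.

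Finally we determine how far $K$-finiteness can be removed. The same relations describe all compactly supported smooth or generalized functions. However, the growth estimate on the minimal principal series is then sufficient \emph{if and only if} $G$ has one conjugacy class of Cartan subalgebras.

The theorems of Arthur and of van den Ban and Schlichtkrull are used, not reproved. Our passage to leading terms, and the restriction theorem for them, follow the method of Khoroshkin, Nazarov and Vinberg \cite{KNV}. Their setting corresponds to polynomial transforms on a complex group, with the trivial $K$-type on one side. Related algebraic results are in \cite{KT,O,BCT}. The link between the Arthur--Campoli relations and distributions supported on $K$ is taken from \cite{BSo}.

The paper is organized as follows. Section \ref{s2} fixes notation, and Sections \ref{s3} and \ref{s4} state the results. In Section \ref{s5} we obtain the recursion from the action of the Casimir operator on moments along horospheres. In Sections \ref{s6} and \ref{s7} we find its polynomial solutions and deduce the reduction to rank one. Section \ref{s8} passes from polynomials to entire functions, by an energy estimate for a wave equation, and completes the proof of the main theorem. Split groups are treated in Section \ref{s9}, and functions that are not $K$-finite in Section \ref{s10}.

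\section{Basic concepts}\label{s2}
Let $\theta$ be the Cartan involution, and $\fg=\fk\oplus\fp$ the Cartan decomposition, determined by $K$. Fix an $\Ad(G)$- and $\theta$-invariant symmetric form $B$ on $\fg$ such that $-B(X,\theta Y)$ is an inner product. Let $P=MAN$ be a minimal parabolic subgroup with $\fa\subset\fp$ and $M\subset K$. We write $\Delta$ for the set of simple restricted roots, $W$ for the Weyl group, and $\rho$ for half the sum of the roots in $\fn$, with multiplicities. The form $B$ gives an identification $\gl\mapsto H_\gl$ of $\fa_\C^*$ with $\fa_\C$, and a bilinear form $\inp\cdot\cdot$ on $\fa_\C^*$. The Casimir elements of $\fg,\fk,\fm,\fa$ relative to $B$ are denoted by $\Omega,\Omega_\fk,\Omega_\fm,\Omega_\fa$. Thus $\Omega_\fk$ and $\Omega_\fm$ are nonnegative in unitary representations.

Let $\tau$ be a unitary double representation of $K$ in a finite dimensional Hilbert space $V$. We write $k_1vk_2$ for $\tau(k_1)v\tau(k_2)$, and likewise for elements $u$ of $U(\fk)$. We put $[u,v]=uv-vu$ and $k\cdot v=kvk^{-1}$. Let $V^M$ be the space of $M$-fixed vectors for the latter action, and $d=\dim V^M$. Evaluation at $e$ identifies the space $\mathcal A_2$ of \cite{BS1} with $V^M$.

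Let $G_R=K\exp(\bar B_R)K$, where $\bar B_R$ is the closed ball of radius $R>0$ in $\fa$. We denote by $C_R^\infty(G:\tau)$ and $C_R^{-\infty}(G:\tau)$ the spaces of smooth and of generalized functions $f:G\to V$ that are supported in $G_R$ and satisfy $f(k_1xk_2)=k_1f(x)k_2$. The unnormalized dual Eisenstein integral of \cite{BS1} is
$$
E^*(\gl:x)v=\int_Ke_\gl(kx)(kv)\,dk,\qquad e_\gl(nak)v=a^{-\gl+\rho}\,vk^{-1}.
$$
With suitably normalized measures, the associated Fourier transform is
\begin{equation}\label{fou}
\cF f(\gl)=\int_GE^*(\gl:x)f(x)\,dx=\int_A\int_Nf(na)\,a^{-\gl-\rho}\,dn\,da\ \in V^M .
\end{equation}

Let $\cO$ and $\cP$ be the spaces of entire and of polynomial functions on $\fa_\C^*$. We give $\cO$ the topology of locally uniform convergence. A \emph{Taylor functional} on $\cO\otimes V^M$ is a finite linear combination of components of derivatives at points. The space $\AC(G,\tau)$ of \emph{Arthur--Campoli functionals} consists of the Taylor functionals that annihilate $E^*(\,\cdot:x)v$ for all $x\in G$ and $v\in V$. Let $\EH_R$, respectively $\EH_R^*$, be the space of $\gf\in\cO$ such that
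$$
\nu_{R,n}(\gf)=\sup_\gl\,(1+|\gl|)^ne^{-R|\Re\gl|}|\gf(\gl)|
$$
is finite for all, respectively for some, $n\in\Z$. These spaces carry their natural Fr\'echet and inductive limit topologies.

\begin{thm}[{\cite{A}; \cite[Thms.~3.6 and 4.2]{BS1}}]\label{known}
The map $\cF$ is a topological linear isomorphism from $C_R^\infty(G:\tau)$ onto the annihilator of $\AC(G,\tau)$ in $\EH_R\otimes V^M$, and from $C_R^{-\infty}(G:\tau)$ onto its annihilator in $\EH^*_R\otimes V^M$.
\end{thm}

For $\ga\in\Delta$ let $L_\ga$ be the centralizer of $\ker\ga$ in $G$. It is of the Harish-Chandra class, it has the same $M$ and $A$ as $G$, and $\ga$ is its only simple root. We use the restrictions of $B$ and $\tau$ for it, so that $\AC(L_\ga,\tau)$ is again a space of functionals on $\cO\otimes V^M$. By Harish-Chandra's functional equations \cite{HC}, see \cite[Lemma 5.3 and \S6]{BS1}, the Fourier transforms for $L_\ga$ satisfy
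\begin{equation}\label{fe}
\gf(\gl)=U_\ga(\gl)\,\gf(s_\ga\gl).
\end{equation}
Here $s_\ga$ is the reflection in $\ga$, and $U_\ga(\gl)={}^\circ C(s_\ga:-\bar\gl)^*$, formed for $L_\ga$, is a rational function with values in $\operatorname{End}(V^M)$.

\section{The explicit Paley--Wiener theorem}\label{s3}
For each $\ga\in\Delta$ fix a root vector $X_\ga\in\fg_\ga$ with $-B(X_\ga,\theta X_\ga)=2/\inp\ga\ga$, and put
$$
Z_\ga=X_\ga+\theta X_\ga\in\fk,\qquad \kappa_\ga=\Omega_\fm/\inp\ga\ga\in U(\fk).
$$
When $\ga$ is understood we write $Z$ and $\kappa$. We also write $\gl=t\ga+\nu$ with $t\in\C$ and $\inp\nu\ga=0$, and often suppress $\nu$.

Given $\gf\in\cO\otimes V^M$, put $\gf_{-1}=0$ and $\gf_0=\gf$, and define $V$-valued meromorphic functions $\gf_1,\gf_2,\dots$ by
\begin{equation}\label{rec}
\begin{split}
2jt\,\gf_j(t)-[\kappa,\gf_j(t)]={}&Z\gf_{j-1}(t+\tfrac12)-\gf_{j-1}(t-\tfrac12)Z\\
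&+\gf_{j-2}(t+1)-\gf_{j-2}(t-1).
\end{split}
\end{equation}
The operator $[\kappa,\cdot\,]$ on $V$ is self-adjoint. If the earlier terms are entire, then $\gf_j$ is entire exactly when, for each eigenvalue $b$ of this operator, the corresponding component of the right-hand side vanishes on the hyperplane $t=b/2j$.

\begin{defi}
We say that $\gf$ satisfies the \emph{moment conditions of order $n$ at $\ga$} if $\gf_j$ is entire for $1\le j\le n$. If this holds for every $n$, we say that $\gf$ satisfies \emph{all moment conditions at $\ga$}.
\end{defi}

Let $n_\ga$ be the largest integer $n\ge0$ such that $2in$ or $-2in$ is an eigenvalue of $[Z_\ga,\cdot\,]$ on $V$, or $0$ if there is none.

\begin{thm}\label{main}
Let $R>0$, and let $\gf$ belong to $\EH_R\otimes V^M$, respectively to $\EH_R^*\otimes V^M$. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] $\gf=\cF f$ with $f$ in $C_R^\infty(G:\tau)$, respectively in $C_R^{-\infty}(G:\tau)$.
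\item[\rm(b)] For each $\ga\in\Delta$, the function $\gf$ satisfies all moment conditions at $\ga$.
\item[\rm(c)] For each $\ga\in\Delta$, the function $\gf$ satisfies {\rm(\ref{fe})} and the moment conditions of order $n_\ga-1$ at $\ga$.
\end{enumerate}
\end{thm}

By Theorem \ref{known}, $\cF$ is a topological isomorphism onto the spaces so described. The next theorem describes the relations themselves, with no hypothesis on growth.

\begin{thm}\label{acthm}
{\rm(a)} $\AC(G,\tau)=\sum_{\ga\in\Delta}\AC(L_\ga,\tau)$.

{\rm(b)} A function $\gf\in\cO\otimes V^M$ is annihilated by $\AC(G,\tau)$ if and only if it satisfies condition {\rm(c)} of Theorem \ref{main}.
\end{thm}

The inclusion $\supset$ in (a) is an instance of the induction of relations used in \cite{A,BS2}. The new assertion is that there are no other relations.

For real $m,n$ with $m-n\in2\Z$, let $\epsilon$ be the sign of $m-n$ and put
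$$
Q_{mn}(t)=\prod_l\,(2t-\epsilon l),
$$
where $l$ runs over the elements of $n+1+2\Z$ between $m$ and $n$. These polynomials are familiar from the case of $\mathrm{SL}(2,\R)$; see \cite{EM,OP2}.

\begin{cor}\label{split}
Assume that $\dim\fg_\ga=1$ for all $\ga\in\Delta$, as is the case for split groups and their finite covers. Let $\gf^\ga_{mn}$ be the component of $\gf$ on which $Z_\ga$ acts by $im$ from the left and by $in$ from the right. It vanishes unless $m-n\in2\Z$. The conditions of Theorem \ref{main} hold if and only if each function
$$
\gl\mapsto\gf^\ga_{mn}(\gl)\big/Q_{mn}\big(\inp\gl\ga/\inp\ga\ga\big)
$$
is entire and $s_\ga$-invariant.
\end{cor}

\begin{rem}\label{sharp}
The order $n_\ga-1$ cannot be lowered in general; see Section \ref{s9}. The growth hypothesis is needed for (b)$\Rightarrow$(c). For $\mathrm{SL}(2,\R)$ and trivial $\tau$, the function $\sin\pi t$ satisfies all moment conditions, but it is not even. In this simplest case the implication is an instance of Carlson's theorem.
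\end{rem}

\section{Functions that are not $K$-finite}\label{s4}
Let $\pi_\gl$ be the representation of $G$ by right translation on the functions $\phi$ with $\phi(nax)=a^{-\gl+\rho}\phi(x)$, realized in $L^2(K)$. For a scalar compactly supported generalized function $f$, the operator $\hat f(\gl)=\pi_\gl(f)$ has the kernel
\begin{equation}\label{radon}
\int_A\cR f(k_1,a,k_2)\,a^{-\gl}\,da,\qquad \cR f(k_1,a,k_2)=a^{-\rho}\int_Nf(k_1^{-1}nak_2)\,dn .
\end{equation}
For $\gd=(\gd_1,\gd_2)\in\widehat K\times\widehat K$ put $|\gd|^2=\gd_1(\Omega_\fk)+\gd_2(\Omega_\fk)$ and $f_\gd=e_{\gd_1}*f*e_{\gd_2}$, where $e_\gamma$ is the idempotent measure on $K$ attached to $\gamma\in\widehat K$. We say that $f$ has type $\gd$ if $f=f_\gd$.

Let $V_\gd$ be the space of kernels of linear maps $L^2(K)_{\gd_2}\to L^2(K)_{\gd_1}$, with the double representation $(kvk')(k_1,k_2)=v(k^{-1}k_1,k'k_2)$. The formula $F(x)(k_1,k_2)=f(k_1^{-1}xk_2)$ identifies the $f$ of type $\gd$ with the $V_\gd$-valued spherical functions $F$, and then $\hat f=\cF F$.

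We call a family $\gf=(\gf_\gd)$ \emph{$R$-admissible} if each $\gf_\gd$ belongs to $\EH_R^*\otimes V_\gd^M$ and satisfies all moment conditions at all $\ga\in\Delta$. By Theorem \ref{main} we then have $\gf_\gd=\hat f_\gd$ for a unique $f_\gd$ of type $\gd$, supported in $G_R$. The Harish-Chandra module of an irreducible tempered representation $\pi$ is a subquotient of that of some $\pi_\gl$. Hence $\gf_\gd(\gl)$ induces on it an operator $\gf_\gd(\pi)$, namely $\pi(f_\gd)$. Put $|\pi|=|\pi(\Omega)|^{1/2}$, and consider for $n\in\Z$ the estimates
\begin{gather}
\sup_{\gd,\pi}\ (1+|\gd|+|\pi|)^n\,\|\gf_\gd(\pi)\|<\infty,\label{Tn}\\
\sup_{\gd,\gl}\ (1+|\gd|+|\gl|)^n\,e^{-R|\Re\gl|}\,\|\gf_\gd(\gl)\|<\infty.\label{Pn}
\end{gather}

\begin{thm}\label{nonfin}
Let $R>0$.
\begin{enumerate}
\item[\rm(a)] The map $f\mapsto(\hat f_\gd)$ is a bijection from $C_R^\infty(G)$, respectively $C_R^{-\infty}(G)$, onto the space of $R$-admissible families that satisfy {\rm(\ref{Tn})} for all, respectively for some, $n$.
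\item[\rm(b)] For functions and families with $\gd_2$ confined to a finite set, {\rm(\ref{Tn})} may be replaced by {\rm(\ref{Pn})}.
\item[\rm(c)] Without that restriction, {\rm(\ref{Tn})} may be replaced by {\rm(\ref{Pn})} if and only if all Cartan subalgebras of $\fg$ are conjugate. This is so for smooth functions and for generalized functions separately.
\end{enumerate}
\end{thm}

\begin{rem}
For smooth functions, (a) is a form of Delorme's theorem \cite{D2} in which the relations are explicit. Part (b) stands in the same relation to the theorems on vector bundles in \cite{OP1}. Delorme imposes estimates on the series attached to all cuspidal parabolic subgroups. Part (c) shows that, without $K$-finiteness, the minimal one does not suffice in general, contrary to Remark~1 in the arXiv version of \cite{OP1}.
\end{rem}

\section{Moments along horospheres}\label{s5}
Fix $\ga\in\Delta$. By induction, $\gf_j(t)$ is a finite sum of translates of $\gf$ in $t$, with operator coefficients that are rational in $t$ and independent of $\nu$. It follows that the moment conditions may be tested for each fixed $\nu$ separately. It also follows that they express the vanishing of certain Taylor functionals, so that they are preserved under locally uniform limits.

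\begin{prop}\label{nec}
If $f\in C_R^{-\infty}(G:\tau)$, then $\cF f$ satisfies all moment conditions at $\ga$.
\end{prop}

\begin{proof}
By regularization we may assume that $f$ is smooth. Define $x:N\to\R$ by letting $x(n)X_\ga$ be the orthogonal projection of $\log n$ to $\R X_\ga$. Since $\ga$ is simple, $X_\ga\perp[\fn,\fn]$, and so $x$ is a homomorphism. For $F\in C_c^\infty(G)\otimes V$ put
$$
\mu_j(F,\gl)=\frac1{j!}\int_A\int_NF(na)\,x(n)^j\,a^{-\gl-\rho}\,dn\,da,
$$
and let $\mu_j=0$ for $j<0$. Write $F(\,\cdot\,;Y)$ and $F(Y;\cdot\,)$ for the derivatives at $s=0$ of $F(\,\cdot\,\exp sY)$ and $F(\exp sY\,\cdot\,)$. For $H\in\fa$ and $X\in\fn$, integration by parts gives
\begin{equation}\label{rules}
\begin{aligned}
\mu_j(F(\,\cdot\,;H),\gl)&=(\gl+\rho)(H)\,\mu_j(F,\gl),\\
\mu_j(F(\,\cdot\,;X),\gl)&=-x(\exp X)\,\mu_{j-1}(F,\gl-\ga),\\
\mu_j(F(H;\cdot\,),\gl)&=(\gl-j\ga-\rho)(H)\,\mu_j(F,\gl),\\
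\mu_j(F(X;\cdot\,),\gl)&=-x(\exp X)\,\mu_{j-1}(F,\gl).
\end{aligned}
\end{equation}
Let $(X_l)$ be an orthonormal basis of $\fn$ consisting of root vectors, with $X_1=|\ga|X_\ga/\sqrt2$, and let $Z_l=X_l+\theta X_l$. Then
\begin{align*}
\Omega&=\Omega_\fm+\Omega_\fa-2H_\rho+2\textstyle\sum_l(X_l^2-X_lZ_l)\\
&=\Omega_\fm+\Omega_\fa+2H_\rho+2\textstyle\sum_l(X_l^2-Z_lX_l).
\end{align*}
We apply the first expression to $f$ from the right and the second from the left. As $\Omega$ is central, the results agree. With $\mu_j(\gl)=\mu_j(f,\gl)$ we obtain
\begin{multline*}
\mu_j(\gl)\big(\inp\gl\gl+\Omega_\fm\big)+|\ga|^2\big(\mu_{j-1}(\gl-\ga)Z+\mu_{j-2}(\gl-2\ga)\big)\\
=\big(\inp{\gl-j\ga}{\gl-j\ga}+\Omega_\fm\big)\mu_j(\gl)+|\ga|^2\big(Z\mu_{j-1}(\gl)+\mu_{j-2}(\gl)\big).
\end{multline*}
Therefore the entire functions
\begin{equation}\label{mom}
\gf_j(\gl)=\mu_j(\gl+\tfrac j2\ga)
\end{equation}
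satisfy (\ref{rec}). By (\ref{fou}), $\gf_0=\cF f$.
\end{proof}

On $V^M$ the left and right actions of $\kappa$ agree, and they define a nonnegative self-adjoint endomorphism. We denote by $\omega$ the operator of multiplication by $t^2+\kappa$ on $\cO\otimes V^M$.

\begin{lemma}\label{omega}
If $\gf$ satisfies all moment conditions at $\ga$, then so does $a(\omega)\gf$ for every entire function $a$ on $\C$.
\end{lemma}

\begin{proof}
For sequences $\Phi=(\gf_j)$ that vanish for $j<0$, put
\begin{align*}
(T_1\Phi)_j(t)&=\big((t-\tfrac j2)^2+\kappa\big)\gf_j(t)+Z\gf_{j-1}(t+\tfrac12)+\gf_{j-2}(t+1),\\
(T_2\Phi)_j(t)&=\gf_j(t)\big((t+\tfrac j2)^2+\kappa\big)+\gf_{j-1}(t-\tfrac12)Z+\gf_{j-2}(t-1).
\end{align*}
The recursion says that $T_1\Phi=T_2\Phi$. In the coordinates $t-j/2$ and $t+j/2$, the operator $T_1$ involves only the first coordinate and the left action, and $T_2$ only the second coordinate and the right action. Hence they commute, and $T_1\Phi$ is an entire solution whenever $\Phi$ is one. Its initial term is $\omega\gf$. This proves the lemma for polynomial $a$, and the general case follows by taking limits.
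\end{proof}

\section{A restriction theorem}\label{s6}
For $\ga\in\Delta$ put $Y_\ga=X_\ga-\theta X_\ga$, $h_\ga=2H_\ga/\inp\ga\ga$ and $\fs_\ga=\fa\oplus\R Y_\ga\subset\fp$. We have
$$
[Z_\ga,h_\ga]=-2Y_\ga,\qquad [Z_\ga,Y_\ga]=2h_\ga,\qquad [Z_\ga,\ker\ga]=0.
$$
Thus $\exp\R Z_\ga$ acts on $\fs_\ga$ by rotations about $\ker\ga$. The element $w_\ga=\exp(\frac\pi2Z_\ga)$ represents $s_\ga$, and $w_\ga^2\in M$.

We need the following results of Kostant and Rallis \cite{KR}. Let $\cI=\C[\fp]^K\simeq\C[\fa]^W$, which is a polynomial ring. Let $\cK\subset\C[\fp]$ be the space of $K$-harmonic polynomials, and $K_\C$ the group generated by $\exp\ad\fk_\C$. By a \emph{fibre} we mean a common level set of $\cI$ in $\fp_\C$.
\begin{enumerate}
\item[(i)] Multiplication is an isomorphism $\cI\otimes\cK\to\C[\fp]$.
\item[(ii)] The fibre through $H\in\fa_\C$ consists of the $K_\C$-conjugates of the elements $H+\xi$, with $\xi\in\fp_\C$ nilpotent and commuting with $H$.
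\item[(iii)] An element of $\cK$ that vanishes on a fibre is zero.
\end{enumerate}
For the nilpotent fibre, (iii) expresses that the ideal generated by the invariants without constant term is radical. For the other fibres it follows from this and (i), by taking leading terms.

The next proposition extends \cite[Thm.~2]{KNV} from complex groups to real groups.

\begin{prop}\label{chev}
Let $U$ be a finite dimensional $K$-module and $p:\fa\to U^M$ a polynomial. Assume that for each $\ga\in\Delta$ it extends to an $\exp\R Z_\ga$-equivariant polynomial $p^\ga:\fs_\ga\to U$. Then $p$ extends to a $K$-equivariant polynomial $\fp\to U$.
\end{prop}

\begin{proof}
Let $(F_l)$ be a basis of $(\cK\otimes U)^K$. For regular $H\in\fa$ the vectors $F_l(H)$ form a basis of $U^M$. Indeed, they are independent by (ii) and (iii). They span by (i), since polynomials are dense in the continuous functions on $\Ad(K)H\simeq K/M$. Hence $p=\sum_la_lF_l|_\fa$ with unique rational functions $a_l$. The polynomial $p$ is equivariant under $M$ and the $w_\ga$, so the $a_l$ are $W$-invariant.

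Let $q\in\cI$ be the least common denominator of the $a_l$. Put $b_l=qa_l$ and $F=\sum_lb_lF_l$. We have $F=qp$ on $\fa$, and so, by equivariance,
\begin{equation}\label{plane}
F=q\,p^\ga\quad\text{on }(\fs_\ga)_\C .
\end{equation}
It suffices to show that $q$ is constant. Suppose that it is not. The common zeros of $q$ and the $b_l$ have codimension at least two in $\fa_\C$, as do the intersections of distinct root hyperplanes. So there is an $H\in\fa_\C$, lying on at most one root hyperplane, with $q(H)=0$ and some $b_l(H)\ne0$. We will show that $F$ vanishes on the fibre through $H$. On that fibre $F$ equals $\sum_lb_l(H)F_l$, so this contradicts (iii).

The zero set of $F$ is $K_\C$-stable. If $H$ is regular, we are done, since $F(H)=0$. Otherwise we may assume, after conjugating by $W$, that the centralizer of $H$ is $\fl_\C$, where $\fl=\fl_\ga$ and $\ga\in\Delta$. Put $r=\dim(\fn\cap\fl)$. The elements $\xi$ in (ii) lie in the quadric $\mathcal N$ given by $B(\xi,\xi)=0$ in the space $(\fp\cap[\fl,\fl])_\C$ of dimension $r+1$. The elements $e_\pm=h_\ga\pm iY_\ga$ are nilpotent. Hence $q$ vanishes on $H+\C e_\pm$, and so does $F$, by (\ref{plane}). If $r=1$, then $\mathcal N=\C e_+\cup\C e_-$, and we are done.

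If $r>1$, then $\mathcal N$ is irreducible of dimension $r$. The element $e_+$ lies in the copy of $\mathfrak{sl}(2,\C)$ spanned by $h_\ga,X_\ga,\theta X_\ga$, and all eigenvalues of $\ad h_\ga$ on $\fl$ are even. Therefore $\ad e_+$ has the same rank on $\fl_\C$ as $\ad h_\ga$, namely $2r$. Its restrictions to $(\fk\cap\fl)_\C$ and $(\fp\cap\fl)_\C$ are transposes of each other up to sign, so each has rank $r$. Thus the orbit of $e_+$ under the centralizer of $H$ in $K_\C$ is dense in $\mathcal N$, and $F$ vanishes on $H+\mathcal N$.
\end{proof}

\section{Polynomial solutions and reduction to rank one}\label{s7}
Let $\cE$ be the space of Fourier transforms of the $\tau$-spherical generalized functions supported on $K$. It is contained in $\cM:=\cP\otimes V^M$. Let $\cE_\ga\subset\cM$ be the analogous space for $L_\ga$.

\begin{lemma}\label{lift}
{\rm(a)} A Taylor functional belongs to $\AC(G,\tau)$ if and only if it annihilates $\cE$.

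{\rm(b)} Let $F:\fp\to V$ be a $K$-equivariant polynomial, homogeneous of degree $m$. Then $\cE$ contains a polynomial that equals $F(H_\gl)$ up to terms of lower degree.
\end{lemma}

\begin{proof}
For $Y\in\fp$ and $v\in V$ the polynomial
\begin{equation}\label{der}
\partial_s^m\big|_{s=0}E^*(\gl:\exp sY)v=\int_K\partial_s^m\big|_{s=0}\,e_\gl(\exp s\Ad(k)Y)(k\cdot v)\,dk
\end{equation}
belongs to $\cE$. Indeed, it is the Fourier transform of the $K\times K$-average of a $V$-valued generalized function supported at $e$. If $\cL$ annihilates $\cE$, it follows that the analytic function $x\mapsto\cL[E^*(\,\cdot:x)v]$ vanishes on $\exp\fp$, for all $v$. Since $G=K\exp\fp$, we get $\cL\in\AC(G,\tau)$. The converse is clear from (\ref{fou}).

The polynomial (\ref{der}) has degree at most $m$, and its part of degree $m$ is $(-1)^m\int_KB(H_\gl,\Ad(k)Y)^m\,k\cdot v\,dk$. Now $F$ is a sum of terms $B(\,\cdot\,,Y)^mv$ and equals its own $K$-average. This gives (b).
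\end{proof}

\begin{prop}\label{poly}
The space $\cE$ consists of the $\gf\in\cM$ that satisfy all moment conditions at all $\ga\in\Delta$.
\end{prop}

\begin{proof}
One inclusion follows from Proposition \ref{nec}. Conversely, let $\gf$ have degree $m$ and satisfy the conditions, and fix $\ga$. By induction from (\ref{rec}), $\gf_j$ is a polynomial of degree at most $m-j$. Its homogeneous part $p_j$ of degree $m-j$ satisfies
$$
2jt\,p_j=[Z,p_{j-1}]+2\,\partial_tp_{j-2}.
$$
Hence the polynomial $p^\ga(t,\nu,s)=\sum_js^jp_j(t,\nu)$ satisfies
\begin{equation}\label{rot}
2(t\partial_s-s\partial_t)\,p^\ga=[Z,p^\ga].
\end{equation}
Identify $(t,\nu,s)$ with $H_\nu+\frac12|\ga|^2(th_\ga-sY_\ga)\in\fs_\ga$. Then (\ref{rot}) says that $p^\ga$ is $\exp\R Z_\ga$-equivariant. Thus the leading term $p_0$ of $\gf$ satisfies the hypothesis of Proposition \ref{chev}. By Lemma \ref{lift}(b) we can lower the degree of $\gf$ by subtracting an element of $\cE$. Induction on $m$ completes the proof.
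\end{proof}

The recursion at $\ga$ is the same for $G$ and for $L_\ga$. Applying the proposition to all these groups, we find that
\begin{equation}\label{inter}
\cE=\textstyle\bigcap_{\ga\in\Delta}\cE_\ga .
\end{equation}

\begin{proof}[Proof of Theorem \ref{acthm}{\rm(a)}]
The inclusion $\supset$ follows from (\ref{inter}) and Lemma \ref{lift}(a).

The center $\cZ$ of $U(\fg)$ acts $\cP$-linearly on $\cM$ through Harish-Chandra's homomorphism $\cZ\to Z(\fm)\otimes\cP$, where $Z(\fm)$ is the center of $U(\fm)$. The module $\cM$ is finitely generated over the noetherian ring $\cZ$. The homomorphism factors through the center of $U(\fl_\ga)$, whose action on $\cM$ corresponds under Fourier transform to its action on generalized functions on $L_\ga$. Hence the $\cE_\ga$ are $\cZ$-submodules, and so is $\cE$.

Let $\cL\in\AC(G,\tau)$. It vanishes on $\cE+J\cM$ for some ideal $J\subset\cP$ of finite codimension. The annihilator $I$ of $\cM/J\cM$ in $\cZ$ has finite codimension. We apply the Artin--Rees lemma to the embedding $\cM/\cE\to\bigoplus_\ga\cM/\cE_\ga$ given by (\ref{inter}), and obtain an $n$ such that
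$$
\textstyle\bigcap_\ga(\cE_\ga+I^n\cM)\ \subset\ \cE+I\cM\ \subset\ \ker\cL .
$$
The space $\cM/I^n\cM$ is finite dimensional. Hence $\cL=\sum_\ga\cL_\ga$ on $\cM$, with linear forms $\cL_\ga$ that vanish on $\cE_\ga+I^n\cM$. Since $I^n\cM$ is a $\cP$-submodule of finite codimension, each $\cL_\ga$ is the restriction of a Taylor functional. This functional belongs to $\AC(L_\ga,\tau)$, by Lemma \ref{lift}(a). Finally, a Taylor functional is determined by its restriction to $\cM$.
\end{proof}

We record a by-product that is not used later. Consider the projection $U(\fg)\to U(\fa)U(\fk)$ along $\fn U(\fg)$, followed by evaluation of $U(\fa)$ at $\gl+\rho$. It restricts to the Lepowsky map $U(\fg)^K\to\cP\otimes U(\fk)^M$. In rank one the image has been determined case by case; see \cite{BCT} and the references there.

\begin{cor}
An element $\gf\in\cP\otimes U(\fk)^M$ lies in the image of $U(\fg)^K$ if and only if, for each $\ga\in\Delta$, the recursion {\rm(\ref{rec})} with $\gf_0=\gf$ has a solution in $\cP\otimes U(\fk)$.
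\end{cor}

\begin{proof}
For $\gamma\in\widehat K$, the spherical generalized function $f=\gamma(k)\,dk$ has moments $\mu_0=I$ and $\mu_j=0$ for $j>0$. Write $u\in U(\fg)^K$ as an element of $U(\fn)U(\fa)U(\fk)$. By the first two rules in (\ref{rules}), the functions (\ref{mom}) for $f(\,\cdot\,;u)$ are the images under $\gamma$ of elements $\gf_j\in\cP\otimes U(\fk)$ that do not depend on $\gamma$, and $\gf_0$ is the image of $u$. They satisfy (\ref{rec}), because the $\gamma$ separate $U(\fk)$.

For the converse we repeat the proof of Proposition \ref{poly} with the locally finite $K$-module $U(\fk)$ in place of $V$. An equivariant polynomial $\sum_lB(\,\cdot\,,Y_l)^mu_l$, with $Y_l\in\fp$ and $u_l\in U(\fk)$, is now lifted to $\sum_lY_l^mu_l\in U(\fg)^K$.
\end{proof}

\section{The case of rank one}\label{s8}
Fix $\ga\in\Delta$ and write $w=w_\ga$. Let $\cE^0$ be the space of polynomials in $\cM^0:=\C[t]\otimes V^M$ that satisfy all moment conditions at $\ga$. By Lemma \ref{omega} it is a $\C[\omega]$-module. By Proposition \ref{poly} for $L_\ga$ we have $\cE_\ga=\C[\nu]\otimes\cE^0$. We denote by $\overline{\cE_\ga}$ the closure of $\cE_\ga$ in $\cO\otimes V^M$. It is annihilated by $\AC(L_\ga,\tau)$.

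\begin{lemma}\label{lead}
{\rm(a)} If $t^mv$ is the leading term of an element of $\cE^0$, then $w\cdot v=(-1)^mv$. For $m\ge n_\ga-1$, every nonzero $v\in V^M$ with this property occurs.

{\rm(b)} Let $p\in\cM^0$ satisfy the moment conditions of order $n_\ga-1$, and assume that $q(\omega)p\in\cE^0$ for some polynomial $q\neq0$. Then $p\in\cE^0$.
\end{lemma}

\begin{proof}
(a) The first assertion follows from (\ref{rot}). For the second, write $v=\sum v_n$ with $[Z,v_n]=2in\,v_n$. Only integers $n\equiv m\pmod2$ occur. They satisfy $|n|\le n_\ga\le m+1$, and hence $|n|\le m$. Therefore
$$
\textstyle\sum_n(t+is)^{(m+n)/2}(t-is)^{(m-n)/2}\,v_n
$$
is a polynomial solution of (\ref{rot}) that extends $t^mv$. Apply Proposition \ref{chev} and Lemma \ref{lift}(b) to $L_\ga$, and put $\nu=0$.

(b) Let $t^mv$ be the leading term of $p$. Since $\omega$ multiplies leading terms by $t^2$, we have $w\cdot v=(-1)^mv$. If $m\ge n_\ga-1$, we can use (a) to lower the degree by subtracting an element of $\cE^0$. So we may assume that $m+1\le n_\ga-1$. Let $(\gf_j)$ be the sequence that starts at $p$. For $j\le m+1$, the function $\gf_j$ is a polynomial of degree at most $m-j$. Thus $\gf_m$ is constant and $\gf_{m+1}=0$. By (\ref{rec}), all later terms vanish.
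\end{proof}

The space $V^M$ has a basis $v_1,\dots,v_d$ of eigenvectors of $w$. Choose $p_1,\dots,p_d\in\cE^0$ with these leading coefficients. They are independent over $\C[\omega]$, and their values form a basis of $V^M$ for all but finitely many $t$.

The $\C[\omega]$-module $\cM^0$ is free of rank $2d$. A basis is formed by the $v$ and $tv$, where $v$ runs through an eigenbasis of $\kappa$ in $V^M$. By the elementary divisor theorem there is a basis $b_1,\dots,b_{2d}$ of $\cM^0$ such that
$$
\cE^0=\textstyle\bigoplus_{l\le r}\C[\omega]\,q_l(\omega)b_l ,
$$
with nonzero polynomials $q_l$ and with $r\ge d$. Every $\gf\in\cO\otimes V^M$ can be written as
\begin{equation}\label{expand}
\gf=\textstyle\sum_{l\le2d}a_l(\omega,\nu)\,b_l
\end{equation}
with entire functions $a_l$. For the first basis this is the decomposition into even and odd parts, and a change of basis preserves the assertion.

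Let $\pr_c$ be the spectral projections of $\kappa$ in $V^M$; the eigenvalues $c$ are nonnegative. For $z<0$ put $t_c=i\sqrt{c-z}$, and define, for entire $\psi:\C\to V^M$,
$$
\ev_z\psi=\Big(\sum_c\pr_c\psi(t_c),\ \sum_c\pr_c\psi(-t_c)\Big)\in V^M\oplus V^M .
$$
Then $\ev_z(a(\omega)\psi)=a(z)\,\ev_z\psi$, and the $\ev_zb_l$ form a basis of $V^M\oplus V^M$. The space $E_z:=\ev_z\cE^0$ has dimension $r\ge d$ for all but finitely many $z$.

\begin{lemma}\label{crit}
Let $\gf\in\cO\otimes V^M$ satisfy the moment conditions of order $n_\ga-1$. Assume that for each $\nu$ we have $\ev_z\gf(\,\cdot\,,\nu)\in E_z$ for all but finitely many $z<0$. Then $\gf\in\overline{\cE_\ga}$.
\end{lemma}

\begin{proof}
By the assumption, $a_l=0$ for $l>r$ in (\ref{expand}). Fix $\nu$, and divide $a_l(\,\cdot\,,\nu)$ by $q_l$, with a polynomial remainder $\varrho_l$ of lower degree than $q_l$. The polynomial $p=\sum_{l\le r}\varrho_l(\omega)b_l$ differs from $\gf(\,\cdot\,,\nu)$ by a limit of elements of $\cE^0$. Hence it satisfies the hypotheses of Lemma \ref{lead}(b). So $p\in\cE^0$, which forces $\varrho_l=0$. As $\nu$ was arbitrary, the functions $a_l/q_l$ are entire. Approximating them by polynomials, we see that $\gf\in\overline{\cE_\ga}$.
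\end{proof}

The next proposition shows that, under a growth condition, the moment conditions imply the remaining hypothesis of the lemma. We equip $V^M\oplus V^M$ with the nondegenerate Hermitian form
$$
\{(v_1,v_2),(v_1',v_2')\}=\inp{v_1}{v_1'}-\inp{v_2}{v_2'} .
$$

\begin{prop}\label{flux}
Let $\gf:\C\to V^M$ be entire, with $\|\gf(t)\|\le C(1+|t|)^ne^{R|\Re t|}$, and assume that $\gf$ satisfies all moment conditions. Then $\{\ev_z\gf,E_z\}=0$ for all $z<0$. Moreover, $r=d$, and $\ev_z\gf\in E_z$ for all but finitely many $z<0$.
\end{prop}

\begin{proof}
Let $c_0$ be the largest eigenvalue of $\kappa$ in $V^M$. Let $\cB$ be the space of entire functions $a$ for which $t\mapsto a(t^2+c_0)$ is the Laplace transform of a function in $C_c^\infty(\R)$. Then $a(t^2+c)$ is such a transform for every $c$, since one of the square roots of $t^2+c-c_0$ is at bounded distance from $t$. The restrictions of the $a\in\cB$ to $(-\infty,c_0]$ are dense in the continuous functions vanishing at infinity.

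To prove the first assertion at a given $z$ we may, by Lemma \ref{omega}, replace $\gf$ by $a(\omega)\gf$, where $a\in\cB$ and $a(z)\ne0$. After enlarging $R$ we may thus assume that $\gf$ is the Laplace transform of a smooth function supported in $[-R,R]$. This class is stable under translations, and under division by a linear factor when the quotient is entire. Hence $\gf_j(t)=\int g_j(y)e^{-ty}\,dy$, with $g_j$ smooth and supported in $[-R,R]$.

\emph{A wave equation.} Put $S(y)v=e^{-y/2}Zv-e^{y/2}vZ$; this operator is skew-adjoint on $V$. The recursion becomes
$$
2j\,g_j'-[\kappa,g_j]=S(y)g_{j-1}-2\sinh y\;g_{j-2}.
$$
Integrating from $y=-R$, we find that $\|g_j\|_{C^1}\le Cj^{-1}(\|g_{j-1}\|_\infty+\|g_{j-2}\|_\infty)$. Hence
$$
u(s,y)=\textstyle\sum_j(is)^jg_j(y)
$$
is an entire function of $s$, with values in the $C^1$ functions supported in $[-R,R]$. It satisfies
\begin{equation}\label{wave}
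2s\,\partial_s\partial_yu=[\kappa,u]+is\,S(y)u+2s^2\sinh y\;u .
\end{equation}
For real $s$ and $y$, the operator on the right is self-adjoint on $V$.

\emph{An energy estimate.} Let $s>0$. We take the real part of the inner product of (\ref{wave}) with $\partial_yu$ in $L^2(\R,V)$. The first term on the right contributes zero, and the last one is integrated by parts. This gives
$$
s\frac d{ds}\|\partial_yu\|_2^2\ \le\ Cs\,\|u\|_2\|\partial_yu\|_2-s^2\!\int\cosh y\,\|u\|^2dy\ \le\ \frac{C^2}4\,\|\partial_yu\|_2^2 .
$$
Consequently $\|\partial_yu(s,\cdot)\|_2$ grows at most polynomially as $s\to\infty$.

\emph{A conservation law.} Let $p\in\cE^0$, $a\in\cB$ and $\tilde\gf=a(\omega)p$. Let $b(\nu)$ be the Laplace transform of a test function, with $b(0)=1$. Then $b\tilde\gf$ belongs to $\overline{\cE_\ga}$ and to some $\EH_{R'}\otimes V^M$. By Theorem \ref{known} it is the Fourier transform of a spherical test function $f$ on $L_\ga$. Let $\tilde u$ be the solution of (\ref{wave}) attached to $\tilde\gf$. By (\ref{mom}), with $N$ and $\rho$ now taken for $L_\ga$,
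$$
\tilde u(s,y)=\int_{\{H\in\fa\,:\,\ga(H)=y\}}\int_Nf(n\exp H)\,\exp\!\big(is\,e^{-y/2}x(n)\big)\,e^{-\rho(H)}\,dn\,dH .
$$
This is a Euclidean Fourier transform of a test function, so $\|\tilde u(s,\cdot)\|_2$ decreases rapidly as $s\to\infty$. Hence $\Lambda(s)=\int\inp{\partial_yu}{\tilde u}\,dy$ tends to zero. On the other hand, by integration by parts and the self-adjointness in (\ref{wave}),
$$
2s\,\Lambda'(s)=\int\inp{2s\,\partial_s\partial_yu}{\tilde u}\,dy-\int\inp{u}{2s\,\partial_s\partial_y\tilde u}\,dy=0 .
$$
Thus $\Lambda(0)=0$. By Parseval's formula, this says that
$$
\int_\R\xi\,\inp{\gf(i\xi)}{\tilde\gf(i\xi)}\,d\xi=0 .
$$

In the component $\pr_c$ we substitute $z=c-\xi^2$. The identity takes the form $\int_{-\infty}^{c_0}\overline{a(z)}\,\beta(z)\,dz=0$. Here $\beta$ is integrable and independent of $a$, and $\beta(z)=\{\ev_z\gf,\ev_zp\}$ for $z<0$. By the density of $\cB$, the function $\beta$ vanishes almost everywhere, and by continuity it vanishes for all $z<0$. This proves the first assertion.

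That assertion applies in particular to $\gf\in\cE^0$, so $E_z$ is isotropic. Hence $r=d$, and $E_z$ equals its own orthogonal complement for all but finitely many $z$. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{acthm}{\rm(b)}]
The moment conditions, and (\ref{fe}) at points where $U_\ga$ is regular, are given by Taylor functionals that annihilate $\cE_\ga$. These functionals belong to $\AC(G,\tau)$. Hence the conditions are necessary.

Conversely, assume that they hold, and fix $\ga$. Applying (\ref{fe}) to the polynomials $p_l$ and $\omega p_l$, for $1\le l\le d$, we see that $U_\ga$ depends only on $t$ and commutes with $\kappa$. For all but finitely many $z<0$, equation (\ref{fe}) therefore places $\ev_z\gf(\,\cdot\,,\nu)$ in the $d$-dimensional space of pairs $(\sum_cU_\ga(t_c)\pr_cv,\,v)$, with $v\in V^M$. The same space contains $E_z$, and so equals it for all but finitely many $z$. By Lemma \ref{crit}, $\gf\in\overline{\cE_\ga}$. Thus $\gf$ is annihilated by each $\AC(L_\ga,\tau)$, and hence by $\AC(G,\tau)$.
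\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The equivalence of (a) and (c) follows from Theorems \ref{known} and \ref{acthm}(b). Proposition \ref{nec} shows that (a) implies (b). Assume (b). For each $\ga$ and each fixed $\nu$, the function $\gf(\,\cdot\,,\nu)$ satisfies the hypotheses of Proposition \ref{flux}. Hence $\gf\in\overline{\cE_\ga}$, by Lemma \ref{crit}. Now (a) follows from Theorems \ref{acthm}(a) and \ref{known}.
\end{proof}

\section{Split groups}\label{s9}
\begin{proof}[Proof of Corollary \ref{split}]
Fix $\ga$. Since $\exp\pi Z\in M$, only components with $m-n\in2\Z$ occur. The algebra $\fm$ acts trivially on the line $\fg_\ga$, and so it commutes with $Z$. Therefore the recursion takes place in the space of $\fm$-fixed vectors, where $[\kappa,\cdot\,]=0$. It splits into scalar recursions, in which $Z$ acts by $im$ from the left and by $in$ from the right.

Such a recursion is the one for a one dimensional $\tau$ and the analytic subgroup with Lie algebra spanned by $h_\ga,X_\ga,\theta X_\ga$. This subgroup is a finite cover of $\mathrm{PSL}(2,\R)$. We claim that for it
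\begin{equation}\label{sl2}
\cE^0=Q_{mn}\,\C[t^2].
\end{equation}
By Proposition \ref{flux}, $\cE^0$ is free of rank one over $\C[t^2]$. By (\ref{rot}), its nonzero elements have degree at least $|m-n|/2=\deg Q_{mn}$. So it suffices to show that $Q_{mn}\in\cE^0$. For $m=n$ this is clear. For $m-n=\pm2$ the recursion gives $\gf_1=\pm2i$ and $\gf_j=0$ for $j\ge2$. The general case follows by convolution, under which Fourier transforms multiply. This proves (\ref{sl2}).

By Section \ref{s8}, a scalar function with the growth of Proposition \ref{flux} satisfies all moment conditions exactly when it lies in the closure of (\ref{sl2}). This closure consists of the products of $Q_{mn}$ with even entire functions. Applying this for each $\nu$, we see that condition (b) of Theorem \ref{main} is equivalent to the stated one.
\end{proof}

We can now justify the first assertion of Remark \ref{sharp}. Let $G=\mathrm{SL}(2,\R)$, and let $\tau$ be one dimensional with $n=-m$ and $m\ge2$. Then $n_\ga=m$. The polynomial
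$$
\gf(t)=Q_{m,-m}(t)\big/\big(4t^2-(m-1)^2\big)
$$
satisfies (\ref{fe}), but by Corollary \ref{split} it is not a Fourier transform. At each step of the scalar recursion a new pole can arise only at $t=0$. So the moment conditions of order $m-2$ involve only Taylor coefficients of $\gf$ at points with $|t|\le(m-2)/2$. On the disc $|t|<(m-1)/2$, the function $\gf$ is a locally uniform limit of elements of (\ref{sl2}). Hence it satisfies the moment conditions of order $n_\ga-2$.

\section{Summation over the $K$-types}\label{s10}
In this section we prove Theorem \ref{nonfin}. We view the elliptic element $D=1-\Omega+2\Omega_\fk$ as a distribution supported at $e$. On the $\gamma$-isotypic part of an irreducible unitary representation $\pi$, it acts by a scalar comparable to $1+\gamma(\Omega_\fk)+|\pi|^2$. On the $\gamma$-isotypic part of $\pi_\gl$, its norm is $O(1+\gamma(\Omega_\fk)+|\gl|^2)$.

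\begin{lemma}\label{sob}
There are constants $C$ and $m$ such that
$$
|g(e)|\le C\sup_\pi\|\pi(D^m*g)\|
$$
for all $g\in C_c^\infty(G)$, where $\pi$ runs over the irreducible tempered representations. If all Cartan subalgebras are conjugate, $\pi$ may instead run over the $\pi_\gl$ with $\gl\in i\fa^*$.
\end{lemma}

\begin{proof}
For large $l$, ellipticity and Sobolev's lemma give $|g(e)|\le C\|D^l*g\|_2$. By the Riesz representation theorem and right translation, there is an $h\in L^2(G)$ with $g=h*D^l*g$ for all $g$. By the Plancherel theorem, $\|g\|_2\le\|h\|_2\sup_\pi\|\pi(D^l*g)\|$. Applying this to $D^l*g$, we obtain the estimate with $m=2l$. If all Cartan subalgebras are conjugate, the Plancherel measure is carried by the unitary minimal principal series \cite{HC}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonfin}]
\emph{Necessity.} Injectivity and admissibility follow from Theorems \ref{known} and \ref{main}. For smooth $f$, the estimates (\ref{Tn}) follow from $\|\pi(D^l*f*D^l)\|\le\|D^l*f*D^l\|_1$. A compactly supported generalized function has the form $g_1*D^l+g_2$ with $g_1,g_2\in C_c(G)$, so it satisfies (\ref{Tn}) for some $n$. The transform $\cR f$ in (\ref{radon}) is a smooth, respectively generalized, function supported in $K\times\exp\bar B_R\times K$. The estimates (\ref{Pn}) are the usual Paley--Wiener estimates for its Fourier transform on the group $K\times A\times K$. In the smooth case all these suprema are continuous seminorms of $f$.

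\emph{Sufficiency.} Let $(\gf_\gd)=(\hat f_\gd)$ be $R$-admissible. For $\chi\in C^\infty_{R+1}(G)$ put $\chi^\gd=e_{\gd_2}*\chi*e_{\gd_1}$ and $g_\gd=\chi^\gd*f_\gd$. Then $g_\gd\in C_{2R+1}^\infty(G)$ has type $(\gd_2,\gd_2)$, and
$$
g_\gd(e)=\int_Gf_\gd(x)\chi(x^{-1})\,dx,\qquad \pi(g_\gd)=\pi(\chi^\gd)\,\gf_\gd(\pi).
$$
Assume (\ref{Tn}) for some $n$. We combine Lemma \ref{sob} with the estimates already proved for $\chi$, and find that $\sum_\gd|g_\gd(e)|$ is bounded by a continuous seminorm of $\chi$. Thus $\sum_\gd f_\gd$ converges to an $f\in C_R^{-\infty}(G)$, whose components are the $f_\gd$.

If (\ref{Tn}) holds for all $n$, the bound $\|\pi(\chi^\gd)\|\le\|\chi\|_1$ suffices in this argument, so $f$ is a bounded function. The same applies to every $D^l*f$, and hence $f$ is smooth. This proves (a).

The same argument works with (\ref{Pn}) and the bound $\|\pi_\gl(\chi^\gd)\|\le e^{(R+1)|\Re\gl|}\|\chi\|_1$, provided that
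$$
|g_\gd(e)|\le C(1+|\gd|)^m\,\nu_{2R+1,m}(\hat g_\gd)
$$
with $C$ and $m$ independent of $\gd$ and $\chi$. If $\gd_2$ lies in a finite set, this follows from the continuity of $\cF^{-1}$ in Theorem \ref{known}. If all Cartan subalgebras are conjugate, it follows from Lemma \ref{sob}. This proves (b), and the sufficiency of the condition in (c).

\emph{The counterexample.} Assume that $\fg$ has a Cartan subalgebra that is not maximally split, and let $\xi$ be a regular element of it. A regular semisimple element of $\fm\oplus\fa\oplus\fn$ is $N$-conjugate to an element of $\fm\oplus\fa$, so its centralizer is maximally split. Since $\fm\oplus\fa\oplus\fn$ is the $B$-orthocomplement of $\fn$, it follows that
\begin{equation}\label{invisible}
B(\xi,\Ad(k)\fn)\ne0\quad\text{for all }k\in K .
\end{equation}
We use the fact that a Radon transform detects only singularities conormal to the submanifolds of integration. For $\mathrm{SL}(2,\R)$ this is the invisibility of timelike singularities for the light ray transform; compare \cite{G}.

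By \cite[Thm.~8.1.4]{Ho} there is a $T\in C_R^{-\infty}(G)$ whose wave front set is the single ray through the covector $B(\xi,\cdot\,)$ at $e$. Up to a smooth factor, $\cR T$ is obtained by pulling $T$ back under the submersion $(k_1,n,a,k_2)\mapsto k_1^{-1}nak_2$ and integrating over $N$. At a point mapped to $e$, the tangent space of $N$ is mapped onto $\Ad(k_1^{-1})\fn$. By (\ref{invisible}), no covector in the wave front set of the pull-back vanishes on this tangent space. Hence $\cR T$ is smooth, by \cite[\S8.2]{Ho}. The same holds for $\cR(D^l*T)$, for every $l$.

Let $\cW$ be the Fr\'echet space of $R$-admissible families that satisfy (\ref{Pn}) for all $n$. We have shown that the transforms of all $D^l*T$ belong to $\cW$. Since $T$ is not smooth and the transform is injective, $\cW$ is larger than the image of $C_R^\infty(G)$.

Finally, suppose that $\cW$ were contained in the image of $C_R^{-\infty}(G)$. Let $\cW_s$ be the Fr\'echet space of pairs $(f,\gf)$, where $f$ lies in the Sobolev space $H^{-s}$ and is supported in $G_R$, and $\gf\in\cW$ is its transform. The projections of the $\cW_s$, for $s=1,2,\dots$, would cover $\cW$. By Baire's theorem and the open mapping theorem, one of them would be all of $\cW$. Then all $D^l*T$ would lie in a single space $H^{-s}$, and $T$ would be smooth by elliptic regularity. This contradiction shows that some element of $\cW$ is not the transform of any element of $C_R^{-\infty}(G)$, and completes the proof of (c).
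\end{proof}

\end{document}
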